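\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\font\tencyr=wncyr10 at 12pt
\newcommand{\sha}{\mbox{\tencyr X}}
\newcommand{\ba}{\mbox{\tencyr B}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cores}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
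\title{On the Brauer-Manin obstruction and\\ non-abelian descent for zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for zero-cycles of degree 1 on any smooth projective variety over a number field, descent under linear algebraic groups gives no obstruction beyond that of Brauer and Manin. The groups may be disconnected and non-commutative, the torsors may ramify, and no Tate-Shafarevich group is assumed finite. The theorem of Eriksson and Scharaschkin on the generic period corresponds to abelian covers. As an application, Colliot-Th\'el\`ene's conjecture for Enriques surfaces follows from the same conjecture for K3 surfaces.
\end{abstract}

\tableofcontents

\section{Brauer-Manin obstruction and descent}

We begin with the obstructions to be compared. Let $k$ be a number field with absolute Galois group $\Gamma_k$, and let $X$ be a smooth, projective, geometrically integral $k$-variety. Write $X_v$ and $\ov X$ for its base changes to $k_v$ and $\ov k$. Evaluation and corestriction pair a family $(z_v)$ of zero-cycles on the $X_v$ with a class $\alpha\in\Br X$:
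$$\langle (z_v),\alpha\rangle=\sum_v\inv_v\alpha(z_v)\in\Q/\Z .$$
For $B\subseteq \Br X$, let $Z_0^a(X)^B$ be the set of families of degree 1 orthogonal to $B$. It contains every global zero-cycle of degree 1. Colliot-Th\'el\`ene \cite{CT} conjectures that such a cycle exists whenever $Z_0^a(X)^{\Br X}\neq\emptyset$. Saito \cite{Saito} proved this for curves whose Jacobian has finite Tate-Shafarevich group. It is open for surfaces; see \cite{CTSS} for recent progress.

For arbitrary $X$, Eriksson and Scharaschkin \cite{ES}, using \cite{HS2}, proved one consequence of the conjecture. Suppose that the Albanese variety $A$ has finite $\sha^1(A)$ and that the group $\ba(X)$ of locally constant Brauer classes gives no obstruction. Then the generic period $\widetilde P$ is 1, that is, the semi-Albanese torsor of every dense open $U\subseteq X$ is trivial. Wittenberg \cite{W} and Esnault and Wittenberg \cite{EW} related this condition to the elementary obstruction and to abelian birational sections. It is a statement about \emph{abelian} covers: a torsor lying in a finite Tate-Shafarevich group is trivial exactly when it has an everywhere locally soluble $n$-covering for every $n$. We shall prove the corresponding statement for all covers, and indeed for all torsors under linear groups.

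Let $Y\to U$ be a torsor under a linear algebraic $k$-group $H$. For $L/k$ finite and $\tau\in H^1(L,H)$, a point $x$ of $U_L$ lifts to the twist $Y^\tau$ exactly when the fibre $Y_x$ has class $\tau$. If $X$ has a zero-cycle of degree 1, then the degrees of the fields $L$ over which some twist is everywhere locally soluble have no common factor. This is the \emph{descent obstruction} for zero-cycles, studied in \cite{BB} and refined in \cite{BGNSST}.

For rational points, descent under connected or commutative groups is accounted for by the Brauer group \cite{Ha2}. Descent under non-commutative finite groups is not, and it explains Skorobogatov's counter-example \cite{Sk,HaSk}. For zero-cycles, Balestrieri \cite{Ba} has shown that descent under connected groups is equivalent to the Brauer-Manin obstruction. Non-commutative finite groups have been treated when the total space is rationally connected, by Harpaz and Wittenberg \cite{HW2} and by Linh \cite{Linh}. We make no assumption on the group or on the geometry.

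For a finite set $S$ of places, let $\Br_SX$ be the group of classes in $\Br X$ that vanish on all zero-cycles of degree 0 on $X_v$ for every $v\notin S$. The union of these groups is $\Br X$. The smallest of them, $\Br_\emptyset X$, contains the locally constant classes, and for a curve it consists of them, by local duality. Given $L/k$ finite, we call $(x_w)\in\prod_wX(L_w)$ an \emph{$(S,n)$-approximation} to $(z_v)$ if
$$[L:k]\equiv1 \bmod n\qquad\text{and}\qquad\sum_{w\mid v}[x_w]=z_v\ \text{ in }\CH_0(X_v)/n\quad(v\in S).$$
Here $[x_w]$ is the push-forward along $\spec L_w\to X_v$.

\begin{Thm}\label{main}
Let $(z_v)$ be a family of local zero-cycles of degree 1 on $X$, and let $S$ be a finite set of places, possibly empty. The following are equivalent.
\begin{enumerate}
\item[(i)] The family $(z_v)$ is orthogonal to $\Br_SX$.
\item[(ii)] For every dense open $U\subseteq X$, every torsor $Y\to U$ under a linear algebraic $k$-group $H$ and every $n\geq1$, there are a finite extension $L/k$, a class $\tau\in H^1(L,H)$ and a point of $\prod_wY^\tau(L_w)$ whose image in $X$ is an $(S,n)$-approximation to $(z_v)$.
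\end{enumerate}
\end{Thm}

In particular, no descent obstruction can produce a counter-example to Colliot-Th\'el\`ene's conjecture. Skorobogatov's surface shows that one cannot always take $L=k$.

For finite covers we prove more. By a \emph{Galois cover} of $U$ we mean a connected finite \'etale cover $\ov V\to\ov U$ such that $\ov V\to U$ is Galois. Every connected finite \'etale cover of $\ov U$ is dominated by one. The group $\Pi=\Aut(\ov V/U)$ is an extension
\begin{equation}\label{ext}
1\to G\to\Pi\to\Gamma_k\to1
\end{equation}
with $G$ finite. The \emph{models} $V\to U_L$ of the cover over $L$ correspond to the sections $\Gamma_L\to\Pi$.

\begin{Thm}\label{covers}
Let $(z_v)\in Z_0^a(X)^{\Br_SX}$. Let $\ov V$ be a Galois cover of a dense open $U\subseteq X$, let $N\subseteq\Pi$ be open and normal, and let $n\geq1$. Then there are a finite extension $L/k$, a model $V$ over $L$ and an adelic point $(y_w)$ of $V$ such that
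\begin{enumerate}
\item[(a)] the image of $(y_w)$ in $X$ is an $(S,n)$-approximation to $(z_v)$;
\item[(b)] $(y_w)$ is orthogonal to $(\Br V)[n]$;
\item[(c)] the section defining $V$ maps $\Gamma_L$ onto $\Pi/N$.
\end{enumerate}
\end{Thm}

For abelian covers this gives back $\widetilde P=1$ (Corollary \ref{period}), with $\Br_\emptyset X$ in the role of $\ba(X)$. In Section 4 we remove the restriction to $n$-torsion in (b) for a class of covers that includes K3 surfaces, and deduce the statement on Enriques surfaces. We do not prove Colliot-Th\'el\`ene's conjecture itself; Remark \ref{short} says where the method stops.

The proofs rest on Theorem \ref{recip}, which concerns only the extension (\ref{ext}). A reader willing to accept it needs just the definitions and Lemma \ref{basic} from the next section.

\section{Construction of Brauer classes from reciprocity laws}

Fix an extension of profinite groups (\ref{ext}) with $G$ finite. A \emph{level} is an open normal subgroup $N\subseteq\Pi$ with $N\cap G=1$. It maps isomorphically onto $\Gamma_K$ for a finite Galois extension $K/k$, and
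$$\Pi=\Pi/N\times_{\Gal(K/k)}\Gamma_k.$$
The extension defines a gerbe $\cG=[\spec K/(\Pi/N)]$ over $k$. For a field $F/k$, the set $\cG(F)$ consists of the lifts $\Gamma_F\to\Pi$ of $\Gamma_F\to\Gamma_k$, up to conjugation by $G$. We put $\Br\cG=H^2(\Pi,\mu)$, where $\mu$ is the group of all roots of unity in $\ov k$.

A \emph{local point} at $v$ is a pair $(E,x)$ with $E/k_v$ finite and $x\in\cG(E)$, up to $k_v$-isomorphism. Its degree is $[E:k_v]$. It is \emph{unramified} if $x$ sends the inertia group of $E$ into $N$; the extension $E/k_v$ itself may be ramified. Changing $N$ affects this notion at finitely many places only.

Let $Z_v(\cG)$ be the free abelian group on the local points at $v$. An \emph{adelic cycle} is a family $z_v\in Z_v(\cG)$, all of the same degree, and supported on unramified points for almost all $v$. A \emph{global point} $(L,x)$, with $L/k$ finite and $x\in\cG(L)$, gives the adelic cycle $(\sum_{w\mid v}(L_w,x))_v$.

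A \emph{reciprocity law} on $\cG$ is a function $\lambda$ from local points to a finite subgroup of $\Q/\Z$ with two properties. It vanishes on the unramified points at almost all places, so that it extends by summation to adelic cycles; and it vanishes on every global point. Each $\alpha\in\Br\cG$ defines a reciprocity law, namely $(E,x)\mapsto\inv_E\alpha(x)$. The purpose of this section is to prove the converse.

\begin{Lem}\label{basic}
\begin{enumerate}
\item[(a)] Every local point is a component of a global point.
\item[(b)] A reciprocity law satisfies $\lambda(E',x)=[E':E]\,\lambda(E,x)$ for $E'/E$ finite and $x\in\cG(E)$.
\item[(c)] Every conjugacy class of $\Pi/N$ is the Frobenius class of an unramified point over $k_v$ for infinitely many $v$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) View $\Gamma_E$ as a closed subgroup of $\Gamma_k$. Since $x(\Gamma_E)\cap G=1$, the open subgroup $x(\Gamma_E)N$ meets $G$ trivially for $N$ small. It is therefore the image of a section over a number field $L\subseteq E$. Enlarge $L$ so that it is dense in $E$.

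(b) Let $(L,x)$ be a global point with component $(E,x)$ at $w$, and put $d=[E':E]$. Consider the finitely many other places of $L$ at which $x$ is ramified or $\lambda$ is non-zero on some unramified point. Choose $L'/L$ of degree $d$, totally split at those places and with completion $E'$ above $w$. The assertion is the equality $\lambda(L',x)-d\lambda(L,x)=0$.

(c) Given $\gamma\in\Pi/N$, choose $v$ whose Frobenius in $\Gal(K/k)$ is the image of $\gamma$, and send Frobenius to $\gamma$.
\end{proof}

The next lemma plays the part of Harari's specialization theorem for Brauer groups \cite{Ha1}. An extra condition on the class is needed, because $\Br\cG/\Br k$ is usually infinite.

\begin{Lem}\label{special}
Let $1\to G_1\to\widetilde\Pi\to\Delta\to1$ be an extension of profinite groups with $G_1$ of finite order $m$. Let $\Delta$ act continuously on $\mu$, with $H^3(\Delta,\mu)=0$. Let $\widetilde N\subseteq\widetilde\Pi$ be an open normal subgroup that meets $G_1$ trivially and acts trivially on $\mu_m$. Then there is a finite subgroup $B\subseteq H^2(\widetilde\Pi,\mu)$ with the following property.

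Let $\Pi'\supseteq G_1$ be a closed subgroup with $\Pi'\widetilde N=\widetilde\Pi$, and put $N'=\Pi'\cap\widetilde N$. Let $\alpha\in H^2(\Pi',\mu)$ be such that, for each $g\in G_1$, its restriction to $\langle g\rangle\times N'$ is inflated from $N'$. Then $\alpha$ is the sum of the restriction of an element of $B$ and a class inflated from $\Pi'/G_1$.
\end{Lem}

\begin{proof}
A \emph{crossed pair} for $\Pi'$ is a central extension $\widehat G$ of $G_1$ by $\mu$ together with a continuous action of $\Pi'$. The action must induce the given ones on $\mu$ and $G_1$, and $G_1$ must act by conjugation. An extension of $\Pi'$ by $\mu$ gives a crossed pair by restriction to $G_1$, and there is an exact sequence \cite{Hu}
$$H^2(\Pi'/G_1,\mu)\to H^2(\Pi',\mu)\to\{\text{crossed pairs}\}/{\simeq}\to H^3(\Pi'/G_1,\mu).$$
The profinite version follows from the finite one by a direct limit over finite quotients and finite submodules of $\mu$.

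Let $\widehat G$ be the crossed pair of $\alpha$. The transfer $\widehat G\to\mu$ is $x\mapsto x^m$, so this map is a homomorphism. As $\mu$ is divisible, its kernel $G^\sharp$ is an extension of $G_1$ by $\mu_m$, and $\widehat G=(G^\sharp\times\mu)/\mu_m$. By hypothesis each $g\in G_1$ has a lift of the same order fixed by $N'$. These lifts and $\mu_m$ generate $G^\sharp$. Hence $\Pi'$ acts on $G^\sharp$ through $\Pi'/N'=\widetilde\Pi/\widetilde N$, and $\widehat G$ is the restriction of a crossed pair for $\widetilde\Pi$.

There are finitely many possibilities for $G^\sharp$ with its action of $\widetilde\Pi/\widetilde N$. Each resulting crossed pair comes from a class in $H^2(\widetilde\Pi,\mu)$, since $H^3(\Delta,\mu)=0$. Choose one class for each and let $B$ be the group they generate. The exact sequence for $\Pi'$ finishes the proof.
\end{proof}

\begin{Thm}\label{recip}
Suppose that $\cG$ has an adelic cycle of degree 1. For every reciprocity law $\lambda$ on $\cG$ there is an $\alpha\in\Br\cG$ such that $\lambda(z)=\langle z,\alpha\rangle$ for all adelic cycles $z$.
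\end{Thm}

When $\lambda$ vanishes identically at almost all places, this is essentially the theorem of Harpaz and Wittenberg on homogeneous spaces \cite{HW2}. We need laws that may be non-zero at infinitely many places. The reduction to Sylow subgroups and the induction by fibration are modelled on \cite{HW2}. The choice of a closed point in Step 3 goes back to Salberger \cite{Sal}; see also \cite{HW1}.

\begin{proof}
Splitting $\lambda$ into primary parts, we may fix a prime $\ell$ and suppose that $\lambda$ is $\ell$-primary. We then assume only that $\cG$ has an adelic cycle of degree prime to $\ell$, and argue by induction on $|G|$, for all number fields at once. If $G=1$, Lemma \ref{basic}(b) and the vanishing of $\lambda$ on the $k$-point show that $\alpha=0$ will do.

\medskip\noindent\emph{Step 1: reductions.}
An open subgroup $\Pi'\subseteq\Pi$ of index $d$ defines a gerbe $\cG'$ over a finite extension of $k$ and a finite \'etale map $\pi\colon\cG'\to\cG$ of degree $d$. The law $\lambda$ restricts to $\cG'$. If $z$ is an adelic cycle on $\cG$, then $\pi^*z$ is one on $\cG'$, of degree $[G:G\cap\Pi']\deg z$. If $\alpha'$ represents $\lambda$ on $\cG'$, Lemma \ref{basic}(b) gives
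$$d\,\lambda(z)=\lambda(\pi^*z)=\langle\pi^*z,\alpha'\rangle=\langle z,\cores\alpha'\rangle .$$
So we may replace $\Pi$ by any open subgroup of index prime to $\ell$. We may thus assume that $\Pi/N$ is an $\ell$-group for some level $N$, that $\mu_\ell\subseteq k$, and that $k$ has a complex place $v_0$.

Suppose $G\ne1$, and choose $G_1\subseteq G$ of index $\ell$ and normal in $\Pi$. Then $\Pi/G_1$ is a central extension of $\Gamma_k$ by $\mu_\ell$. Its class in $(\Br k)[\ell]$ is locally trivial, because there are local cycles of degree prime to $\ell$. So it is trivial, and there is a homomorphism $\phi\colon\Pi\to\mu_\ell$ with $G\cap\ker\phi=G_1$.

Take a level $N\subseteq\ker\phi$ acting trivially on $\mu_{|G_1|}$. The gerbe of $G_1\times N$ has a rational point, so by induction $\lambda$ is represented on it by a Brauer class. Since $H^2(\langle g\rangle,\mu)=0$, we can shrink $N$ so that this class vanishes on $\langle g\rangle\times N$ for all $g\in G_1$. Then
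\begin{quote}
$(*)$ for each $g\in G_1$, the law $\lambda$ takes the same value on any two local points of the gerbe of $\langle g\rangle\times N$ over the same field.
\end{quote}
From now on $N$ and the corresponding field $K$ are fixed. Note that $\Pi/G_1N=\mu_\ell\times\Gal(K/k)$.

\medskip\noindent\emph{Step 2: a fibration over $\Gm$.}
Let $\Pi/N$ act on $K[u,u^{-1}]$ by $\gamma u=\phi(\gamma)u$, and put
$$\cW=[\spec K[u,u^{-1}]/(\Pi/N)],\qquad t=u^\ell.$$
Then $\cW\to\cG$ is a $\Gm$-torsor, $t\colon\cW\to\Gm$ is a gerbe, and $t(s\cdot y)=s^\ell t(y)$. The fundamental group of $\cW$ is
$$\widetilde\Pi=\Pi\times_{\mu_\ell\times\Gamma_k}\Delta,\qquad \Delta=\pi_1(\Gm)=\widehat\Z(1)\rtimes\Gamma_k.$$
It is an extension of $\Delta$ by $G_1$, and also of $\Pi$ by $\ell\widehat\Z(1)$. Put $\Br\cW=H^2(\widetilde\Pi,\mu)$. The Hochschild-Serre spectral sequence gives an exact sequence
\begin{equation}\label{res}
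\Br\cG\to\Br\cW\xrightarrow{\ \rho\ }H^1(\Pi,\Q/\Z).
\end{equation}
Let $y\in\cW(E)$ lie over $x\in\cG(E)$. Restricting to the fibre $\Gm$ over $x$ we find, for a suitable sign of $\rho$,
\begin{equation}\label{cyclic}
\beta(s\cdot y)-\beta(y)=(\rho(\beta)\circ x,\,s)\in\Br E\qquad(\beta\in\Br\cW,\ s\in E^*).
\end{equation}

We have $H^3(\Delta,\mu)=0$, because $H^3(k,\mu)=H^3(k,\Gm)=0$ and $H^2(k,\Q/\Z)=0$ by class field theory. Let $B\subseteq\Br\cW$ be given by Lemma \ref{special}, with $\widetilde N$ the inverse image of $N$.

For $L/k$ finite and $\theta\in L^*$, the fibre $\cW_\theta$ is a gerbe over $L$ with geometric group $G_1$. Its fundamental group is a closed subgroup of $\widetilde\Pi$, which maps isomorphically onto the open subgroup
$$\Pi_\theta=\{\gamma\in\Pi\text{ above }\Gamma_L\mid \phi(\gamma)=\gamma(\theta^{1/\ell})/\theta^{1/\ell}\}$$
of $\Pi$. Call $\theta$ \emph{generic} if $L$ is linearly disjoint from $K$ and $\theta$ is not an $\ell$-th power in $LK$. Equivalently, $\Pi_\theta N=\Pi$. We claim:
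\begin{quote}
$(**)$ if $\theta$ is generic and $y$ is an adelic point of $\cW_\theta$ over $L$ orthogonal to $B$, then $\lambda(y)=0$.
\end{quote}
By induction, $\lambda$ is represented on $\cW_\theta$ by a class $\alpha_\theta$. Write $N\cap\Pi_\theta\simeq\Gamma_{L'}$. For $g\in G_1$ we have
$$H^2(\langle g\rangle\times\Gamma_{L'},\mu)=\Br L'\oplus H^1(L',\Hom(\langle g\rangle,\mu)),$$
and the second summand is evaluated at local points by cup product. By $(*)$ and local duality, the second component of $\alpha_\theta$ vanishes at every finite place. The Galois action on $\Hom(\langle g\rangle,\mu)$ is trivial, so this component is zero by Chebotarev's theorem. Lemma \ref{special} now gives $\alpha_\theta\in B|_{\cW_\theta}+\Br L$, which proves $(**)$.

\medskip\noindent\emph{Step 3: moving a cycle into one fibre.}
Call a local point of $\cW$ \emph{integral} if $t$ is a unit there and its image in $\cG$ is unramified. Each class in $\Br\cW$ vanishes on the integral points at almost all places. Let $\cZ$ be the group of families of local cycles on $\cW$, all of one degree and supported on integral points for almost all $v$. Sending a local point $(E,y)$ to $N_{E/k_v}t(y)$ defines a homomorphism $\nu\colon\cZ\to\mathbb A_k^*$ to the id\`eles. We show that
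\begin{equation}\label{claim}
\nu(z)\in k^*\ \text{ and }\ z\perp B\quad\Longrightarrow\quad\lambda(z)=0 .
\end{equation}

Put $a=\nu(z)$. Choose a finite set $\Sigma$ containing the archimedean places, those dividing $\ell$ and those ramified in $K$. Take it so large that, outside $\Sigma$, the cycle $z$ is integral and both $\lambda$ and $B$ vanish on integral points. Let $n\geq1$ kill $\lambda$ and $B$. By (\ref{cyclic}), replacing $y$ by $s^n\cdot y$ changes no value of $\lambda$ or $B$. In particular $\lambda$, $B$ and $\nu$ are all trivial on the cycle
$$(n\ell-1)\,[y]+[t(y)^{-n}\cdot y].$$
Adding such cycles, we make the $z_v$ for $v\in\Sigma$ effective, of a common degree $D\geq2$.

Now $z_v$ is a point of $\cW$ over an \'etale $k_v$-algebra of degree $D$, and its coordinate $t$ has norm $a$. Move this coordinate slightly, keeping its norm, so that it generates the algebra. Its characteristic polynomial $P_v$ is then separable, with constant term $(-1)^Da$.

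Choose two further places $v_1,v_2\notin\Sigma$ that split completely in $K$. At each choose a monic, integral, separable polynomial of degree $D$ with the same constant term. Take $P_{v_1}$ irreducible, which is possible because $a$ is the norm of a unit in the unramified extension of degree $D$. Take $P_{v_2}$ split, with a root that is not an $\ell$-th power.

By strong approximation away from $v_0$, there is a monic $P\in k[T]$ of degree $D$ with constant term $(-1)^Da$, close to $P_v$ for $v\in\Sigma\cup\{v_1,v_2\}$, $v\neq v_0$, and integral outside $\Sigma$. Let $\theta$ be the class of $T$ in $L=k[T]/P$. The conditions at $v_1$ and $v_2$ show that $L$ is a field and that $\theta$ is generic.

We construct an adelic point $y$ of $\cW_\theta$. Above $\Sigma\setminus\{v_0\}$, the values of $\theta$ differ from the coordinates of the points of $z_v$ by $n\ell$-th powers, and we take the corresponding translates of those points. Above $v_0$ there is no choice to make. At the remaining places $\theta$ is a unit, so $\Gamma_{L_w}\to\mu_\ell\times\Gal(K/k)$ is unramified. Lifting Frobenius to $\Pi/N$ gives an integral point. Then $\lambda$ and $B$ take the same values on $y$ as on $z$, and (\ref{claim}) follows from $(**)$.

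\medskip\noindent\emph{Step 4: conclusion.}
Since $B$ is finite, (\ref{claim}) shows that $\lambda$ agrees on $\nu^{-1}(k^*)$ with some $b\in B$. So $\lambda-b=\chi\circ\nu$ for a character $\chi$ of $\nu(\cZ)k^*/k^*$.

The kernel of $\chi$ contains the image of an open subgroup of $\mathbb A_k^*$. Indeed, differences of integral $k_v$-points give the product of the $\cO_v^*$ over almost all $v$. At each remaining place, the cycles $[s^n\cdot y]-[y]$ give the open subgroup $(N_{E/k_v}E^*)^{n\ell}$. Hence $\chi$ extends to a continuous character of finite order of the id\`ele class group. By class field theory, $\lambda$ is represented on $\cZ$ by $\beta=b+(\chi,t)\in\Br\cW$.

Finally, $\lambda(s\cdot y)=\lambda(y)$ for all $s$ and $y$. By (\ref{cyclic}) and local duality, $\rho(\beta)\circ x=0$ for every non-archimedean local point $x$ of $\cG$. Lemma \ref{basic}(c), applied to a level on which $\rho(\beta)$ vanishes, gives $\rho(\beta)=0$. By (\ref{res}), $\beta$ comes from some $\alpha\in\Br\cG$. Every adelic cycle of $\cG$ lifts to $\cZ$, so $\alpha$ represents $\lambda$.
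\end{proof}

\section{Proofs of the Main Theorems}

The plan is as follows. A Galois cover defines a gerbe, almost all of whose unramified points come from points of $U$ (Lemma \ref{soluble}). Theorem \ref{recip} will give a global cycle on the gerbe in which the other local points occur with highly divisible multiplicity. We deform that cycle to a single point with no such components (Lemma \ref{merge}). Linear groups are reduced to finite ones by Lemma \ref{finite}.

Let $\ov V$ be a Galois cover of $U$, with gerbe $\cG$. There is a natural map $U\to\cG$, whose fibre over $x\in\cG(F)$ is the corresponding model $V^x\to U_F$. Call a local point $(E,x)$ \emph{soluble} if $V^x(E)\neq\emptyset$, that is, if $x$ is the image of a point of $U(E)$.

\begin{Lem}\label{soluble}
At almost all places, every unramified local point is soluble. Moreover there is an integer $n_1$ such that every local point, at any place, becomes soluble over an extension of degree dividing $n_1$.
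\end{Lem}

\begin{proof}
For a level $N$, the quotient $\ov V/N$ is a geometrically integral $K$-variety and a $\Pi/N$-torsor over $U$. Away from finitely many places this torsor spreads out, with smooth geometrically integral fibres over the integers of $K$. If $x$ is unramified, $V^x$ then has a smooth $\cO_E$-model whose special fibre is a form of one of these fibres. Their Betti numbers are bounded, so the Lang-Weil estimate holds uniformly for their forms. For large residue fields we get a point, which lifts by Hensel's lemma.

If $U$ has a closed point of degree $d$, every $V^x$ has one of degree at most $d|G|$. Take $n_1=(d|G|)!$.
\end{proof}

\begin{Lem}\label{merge}
Suppose that $k$ has a complex place $v_0$. Let $n\geq1$ and $q=nn_1$. Let $z$ be a non-empty sum of global points of $\cG$ whose component in $Z_v(\cG)$ is $e_v+q\,r_v$. Here $e_v$ and $r_v$ are effective, $e_v$ consists of soluble points, and $r_v=0$ for almost all $v$. Let $\Sigma$ be a finite set of places.

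Then there is a global point $(L,\tau)$, all of whose components are soluble, with $[L:k]\equiv\deg z \bmod q$ and with component $e_v+n\cdot(\text{effective})$ at each $v\in\Sigma$.
\end{Lem}

\begin{proof}
Enlarge $\Sigma$ to contain the archimedean places and all $v$ with $r_v\neq0$. We put $z$ on a suitable curve and move it there. The last step uses generalized Jacobians in the manner of Moret-Bailly \cite{MB}.

\medskip\noindent\emph{The curve.}
Choose a level $N\neq\Pi$. In the regular representation of $\Pi/N$, let $\Omega$ be the open set where the coordinates are distinct. Put $Z=\Omega_K/(\Pi/N)$, for the diagonal action. This is a smooth, affine, geometrically integral $k$-variety of dimension $r\geq2$ with a map to $\cG$. By Hilbert's Theorem 90, its fibre $Z^x$ over any $x\in\cG(F)$ is a dense open subset of an affine space over $F$. The \emph{type} of a zero-cycle on $Z_v$ is its image in $Z_v(\cG)$. It is locally constant on reduced effective cycles, by Krasner's lemma, and every local point is the type of a closed point.

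Fix a smooth projective compactification $Z^c\subseteq\mathbb P^M$ and a large integer $d$. Let $\mathcal H$ be the variety of $(r-1)$-tuples $h$ of forms of degree $d$ that cut out on $Z^c$ a smooth curve $C_h^c$ transverse to the boundary divisor. Put $C_h=C_h^c\cap Z$ and $\fm=C_h^c\setminus C_h\ne\emptyset$. Let $\Pic_\fm(C_h)$ be the group of divisors on $C_h$ modulo those of functions equal to 1 on $\fm$. These are the groups of rational points of the fibres of a smooth group scheme over $\mathcal H$, an extension of the Picard scheme by a torus. Multiplication by $q$ is \'etale on it.

Regard $z$ as a point $x$ of $\cG$ over an \'etale $k$-algebra $R$. Let $\mathcal P$ be the variety of pairs $(p,h)$, where $p$ lies in the Weil restriction of $Z^x$ from $R$ to $k$ and embeds $\spec R$ as a divisor in $C_h$. For $d\geq\deg z$, it is open in a vector bundle over an open subset of affine space. So it satisfies weak approximation.

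For $v\in\Sigma$, split $R\otimes k_v$ into two factors, of types $e_v$ and $q\,r_v$. For $(p,h)\in\mathcal P(k_v)$ this splits the divisor as $p=p'_v+p''_v$. The condition
\begin{equation}\label{div}
p''_v\in q\,\Pic_\fm(C_{h})
\end{equation}
over $k_v$ is open on $\mathcal P(k_v)$. It is also non-empty. To see this, choose one closed point of $Z_v$ of each type occurring in $z$. By Bertini's theorem \cite{AK}, some curve $C_h$ over $k_v$ passes through them. Send each factor of $R\otimes k_v$ to a point of $C_h$ near the chosen point of its type, keeping the images distinct. Nearby points have the same class in $\Pic_\fm(C_h)/q$, and each type occurs in $p''_v$ with multiplicity divisible by $q$. This gives (\ref{div}).

Weak approximation now gives $(p,h)\in\mathcal P(k)$ satisfying (\ref{div}) at all $v\in\Sigma$. Write $C=C_h$ and fix a closed point $Q$ of $C$. Choose a finite set $\Sigma'\supseteq\Sigma$ outside which unramified points are soluble and $C^c$ has a smooth projective model such that $p$ and $Q$ do not meet $\fm$, and such that integral points of $C$ have unramified type. For $v\in\Sigma'\setminus\Sigma$ put $p'_v=p$.

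\medskip\noindent\emph{The local divisors.}
Put $D=p+qmQ$ with $m$ large. For $v\in\Sigma'$ we have $D=p'_v+qD_v$ in $\Pic_\fm(C_v)$, with $D_v$ of large degree. By Riemann-Roch we may take $D_v$ effective, reduced and disjoint from $p'_v$, and the Abel-Jacobi map on divisors of this degree is smooth.

Write $D_v=\spec F$ with $F=\prod E_j$. Choose $E'_j/E_j$ of degree $d_j\mid n_1$ over which the type of the $j$-th point becomes soluble, and put
$$F'=\prod_j(E'_j)^{q/d_j}.$$
This is an \'etale $F$-algebra of rank $q$. Let $\xi$ generate it over $F$, and let $s$ be a function on $C_v$ that is \'etale along $D_v$. For small $\epsilon\in k_v$ and $\eta\in F$, there is a point of $C(F')$ near $D_v$ at which
$$s=s|_{D_v}+\eta+\epsilon\xi.$$
For $\epsilon=0$ its class is $q$ times that of a point of $C(F)$, so the class is submersive in $\eta$. By the implicit function theorem, for small $\epsilon\neq0$ there is a small $\eta$ for which the class is exactly $qD_v$.

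The geometric points so obtained are distinct, since $s$ separates those near one geometric point of $D_v$. Adding $p'_v$, we get a reduced effective divisor $D'_v$ on $C_v$ in the class of $D$. Its type consists of soluble points, and has the form $e_v+n\cdot(\text{effective})$ because $n$ divides each $q/d_j$.

\medskip\noindent\emph{The global divisor.}
The effective divisors on $C$ in the class of $D$ are the zero loci of the sections in the affine space
$$1+H^0(C^c,\cO(D-\fm))\subseteq H^0(C^c,\cO(D)).$$
By strong approximation away from $v_0$, there is such a section over $k$ whose divisor is close to $D'_v$ for $v\in\Sigma'\setminus\{v_0\}$, and which lies in the corresponding integral affine space outside $\Sigma'$. The universal divisor is an affine space bundle over $C$, hence geometrically integral. So finitely many further congruence conditions outside $\Sigma'$ make our divisor a closed point \cite{Ek}. Let $(L,\tau)$ be its image in $\cG$.

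Above $\Sigma'\setminus\{v_0\}$ it has the type of $D'_v$. The same holds above $v_0$, where the type depends only on the degree. Outside $\Sigma'$ the section is a unit along $\fm$, so the point is integral on $C$ and its components are soluble. Finally $[L:k]=\deg D\equiv\deg z\bmod q$.
\end{proof}

The following is a variant of a result of Chernousov, Gille and Reichstein \cite{CGR}. We give the argument for the reader's convenience.

\begin{Lem}\label{finite}
A torsor over $k(X)$ under a linear algebraic $k$-group $H$ is induced from a torsor under a finite $k$-subgroup of $H$.
\end{Lem}

\begin{proof}
Unipotent groups have trivial $H^1$, so a Levi decomposition lets us suppose that $H^0$ is reductive. The twisted form of $H^0$ has a maximal torus, so the torsor reduces to the normalizer of a maximal $k$-torus $T$. We may thus suppose $H^0=T$.

There is a finite $k$-subgroup $H_0$ with $H=TH_0$ \cite{Br}. If $Y$ is our torsor, then $Y/H_0$ is a torsor under a form $T'$ of $T/(T\cap H_0)$, and its class is killed by some $m\geq1$. Let $H_1$ be the finite group generated by $H_0$ and $\{x\in T\mid x^m\in H_0\}$. Then $Y/H_1=(Y/H_0)/T'[m]$ has a rational point, so $Y$ reduces to $H_1$.
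\end{proof}

\begin{proof}[Proof of Theorem \ref{covers}]
We first prove (a) and (c). Shrink $N$ to a level, with field $K$. We may suppose that $k$ has a complex place. Indeed, let $k'/k$ be an extension of degree $2n+1$, linearly disjoint from $K$ and with a complex place, and let $S'$ be the set of places above $S$. Corestriction maps $\Br_{S'}X_{k'}$ into $\Br_SX$, so the hypothesis holds over $k'$. The conclusion over $k'$ implies that over $k$.

Choose zero-cycles $z'_v$ of degree 1 on the $U_v$ such that $z'_v$ is rationally equivalent to $z_v$ for $v\in S$ and is an integral $k_v$-point for almost all $v$. They define an adelic cycle $z'$ of degree 1 on $\cG$. Put $q=nn_1$ and
$$M=\Z/q\ \oplus\ \bigoplus_{v\in S}Z_v(\cG)/q\ \oplus\ \bigoplus_{v\notin S}Z_v(\cG)/(q,\ \text{soluble points}).$$
By Lemma \ref{soluble} every adelic cycle has a class in $M$, the first coordinate being its degree. We claim that the class of $z'$ is that of an integral combination $z$ of global points.

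If not, some character $\psi$ of $M$ kills all global points but not $z'$. Reading the degree at one fixed place, we see that $\psi$ is given by a reciprocity law. Let $\alpha\in\Br\cG$ represent it (Theorem \ref{recip}), and pull $\alpha$ back to $U$. For $v\notin S$, the class $\alpha$ vanishes on the zero-cycles of degree 0 on $U_v$, since these have class 0 in $M$. For almost all $v$ it also vanishes at the point $z'_v$, and hence on all of $U(k_v)$.

By a theorem of Harari \cite[Th\'eor\`eme 2.1.1]{Ha1}, a class in $\Br U$ that is not in $\Br X$ takes a non-zero value on $U(k_v)$ for infinitely many $v$. So $\alpha\in\Br X$, and by the moving lemma $\alpha\in\Br_SX$. But then
$$\psi(z')=\langle(z'_v),\alpha\rangle=\langle(z_v),\alpha\rangle=0,$$
a contradiction. This proves the claim.

For $v\in S$, let $z''_v$ be an effective zero-cycle on $U_v$ congruent to $z'_v$ modulo $q$, and let $e_v$ be its image in $Z_v(\cG)$. We may add to $z$ any global point with multiplicity $q$. By Lemma \ref{basic}(a) and (c) we can therefore arrange the following.
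\begin{itemize}
\item The cycle $z$ is effective and non-zero.
\item For $v\in S$, its component is $e_v+q\cdot(\text{effective})$.
\item Each conjugacy class of $\Pi/N$ is the Frobenius class of a soluble unramified component of $z$ at some place outside $S$.
\end{itemize}
For $v\notin S$, let $e_v$ be the soluble part of the component of $z$. The remaining multiplicities are divisible by $q$.

Apply Lemma \ref{merge}, with $\Sigma$ containing $S$ and the places just used. We obtain $(L,\tau)$ with $[L:k]\equiv1\bmod n$ such that $V=V^\tau$ has points in all completions. The image of $\Gamma_L$ in $\Pi/N$ meets every conjugacy class, so it is the whole group. This is (c).

Let $v\in S$. Some of the places $w\mid v$ correspond to the points of $z''_v$, and for these we take $y_w\in V(L_w)$ above the given point. The others fall into sets of $n$ places with isomorphic local points, and within each set we take corresponding points $y_w$. Above the places outside $S$ we take any points, almost all of them integral. This gives (a).

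It remains to obtain (b). The group $H^2(\ov V,\mu_n)$ is finite and dies over an algebraic closure of the function field. So there are Galois covers $\ov V_2\to\ov V_1$ of a smaller open subset of $X$, mapping to $\ov V$, such that the maps
$$H^2(\ov V,\mu_n)\to H^2(\ov V_1,\mu_n)\qquad\text{and}\qquad H^1(\ov V_1,\mu_n)\to H^1(\ov V_2,\mu_n)$$
are zero. Apply (a) and (c) to $\ov V_2$ and the inverse image of $N$. The resulting section defines models $V_2\to V_1\to V$ over $L$. By Hochschild-Serre, every class of $H^2(V,\mu_n)$ becomes constant on $V_2$. The image in $V$ of our adelic point of $V_2$ is therefore orthogonal to $(\Br V)[n]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). By Lemma \ref{finite}, after shrinking $U$ we may suppose that $H$ is finite. Choose a Galois cover $\ov V$ of $U$ over which $Y$ is trivial. Then $Y$ is given by a cocycle $c\colon\Pi\to H(\ov k)$. Apply Theorem \ref{covers}, and let $\tau\in H^1(L,H)$ be the pull-back of $c$ along the section defining $V$. The fibre of $Y$ at the image of $y_w$ has class $\tau$ over $L_w$, so that image lifts to $Y^\tau$.

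Assume (ii), and let $\alpha\in\Br_SX$ be killed by $n$. By Gabber's theorem, $\alpha$ is the class of a $\mathrm{PGL}_m$-torsor $Y\to X$ for some $m$. Let $(x_w)$ be an $(S,n)$-approximation that lifts to a twist $Y^\tau$. The $\alpha(x_w)$ are the localizations of the image of $\tau$ in $\Br L$, so their invariants sum to zero. On the other hand,
$$\sum_{w\mid v}\inv_w\alpha(x_w)=\inv_v\alpha(z_v)$$
for every $v$. This is clear for $v\in S$. For $v\notin S$ it holds because $\sum_{w\mid v}[x_w]-[L:k]z_v$ has degree 0. Hence $\langle(z_v),\alpha\rangle=0$.
\end{proof}

\begin{Cor}[cf.\ \cite{ES}]\label{period}
If $\sha^1(A)$ is finite and $Z_0^a(X)^{\Br_\emptyset X}\neq\emptyset$, then $\widetilde P=1$.
\end{Cor}

\begin{proof}
Let $T$ be the semi-Albanese torsor of a dense open subset of $X$, under the semi-abelian variety $J$. Its class lies in $\sha^1(J)$, which is finite \cite{HS1}, say of order $n$. By functoriality and birational invariance, the Brauer-Manin hypothesis passes to a smooth projective compactification of $T$.

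Apply Theorem \ref{covers} to the cover of $\ov T\simeq\ov J$ given by multiplication by $n$, and let $V$ be the resulting model. The action of $J_L$ on $T_L$ through multiplication by $n$ lifts uniquely to $V$. This makes $V$ a torsor with $n[V]=[T_L]$ in $\sha^1(J_L)$. Hence $[T]=[L:k][T]=n\cores[V]=0$.
\end{proof}

\section{A description of the \'etale Brauer obstruction}

In this section $Y\to X$ is a torsor under a finite $k$-group, with $Y$ geometrically connected. Then $\ov Y$ is a Galois cover of $X$, and its models are the twists of $Y$. A zero-cycle of degree 1 on $X$ gives twists with rational points, over fields whose degrees have no common factor. The \'etale Brauer obstruction asks only that such twists have no Brauer-Manin obstruction. Theorem \ref{covers}(b) deals with Brauer classes of any given order. Under a finiteness assumption we can deal with all classes at once, controlling the Brauer group under field extension as in the work of Liang \cite{Li}.

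\begin{Thm}\label{etale}
Suppose that $H^1(Y,\cO_Y)=0$ and that $(\Br\ov Y)^{\Gamma_K}$ is finite for every finite extension $K/k$. If $Z_0^a(X)^{\Br X}\neq\emptyset$, then for every $n\geq1$ there is a twist $Y'$ of $Y$, over a field $L$ with $[L:k]\equiv1\bmod n$, such that $Z_0^a(Y')^{\Br Y'}\neq\emptyset$.

In particular, Colliot-Th\'el\`ene's conjecture for the twists of $Y$ over finite extensions of $k$ implies the conjecture for $X$.
\end{Thm}

\begin{proof}
Replacing $n$ by a multiple, we may suppose that $X$ and all twists of $Y$ have zero-cycles of degree $n$. The group $\Pi=\Aut(\ov Y/X)$ acts on the finitely generated group $\Pic\ov Y$ through a finite quotient. So one integer $e_1\geq1$ kills $H^1(\Pi',\Pic\ov Y)$ for all closed subgroups $\Pi'\subseteq\Pi$. Let $e_2$ be the exponent of $(\Br\ov Y)^\Pi$, and let $N$ be the kernel of the action of $\Pi$ on the finite group $(\Br\ov Y)[ne_2]$. Apply Theorem \ref{covers} with this $N$ and the integer $2ne_1e_2$. We get $Y'$ over $L$ and an adelic point $(y_w)$.

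By (c), the groups $\Gamma_L$ and $\Pi$ have the same invariants in $(\Br\ov Y)[ne_2]$. It follows that $e_2$ kills the $n$-primary part of $(\Br\ov Y)^{\Gamma_L}$. By Hochschild-Serre, $e_1e_2\alpha$ is then constant for every $n$-primary $\alpha\in\Br Y'$. As $2\Br L$ is divisible, such an $\alpha$ is the sum of a constant and a class killed by $2e_1e_2$. By (b) it is orthogonal to $(y_w)$.

The prime-to-$n$ part of $\Br Y'/\Br L$ has finite exponent $e$, again by Hochschild-Serre and the hypotheses. Write $ae+bn=1$, and let $Q$ be a zero-cycle of degree $n$ on $Y'$. The family $(ae\,y_w+bQ)_w$ has degree 1 and is orthogonal to $\Br Y'$.

For the last assertion, a zero-cycle of degree 1 on $Y'$ gives one of degree $[L:k]$ on $X$. Since $X$ also has one of degree $n$, it has one of degree 1.
\end{proof}

\begin{Cor}
If the Brauer-Manin obstruction for zero-cycles of degree 1 is the only one on K3 surfaces over number fields, then it is the only one on Enriques surfaces.
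\end{Cor}

\begin{proof}
The canonical double cover of an Enriques surface is a K3 surface. It satisfies the finiteness hypothesis by a theorem of Skorobogatov and Zarhin \cite{SZ}.
\end{proof}

By Ieronymou \cite{Ie}, the assumption on K3 surfaces follows from Skorobogatov's conjecture on their rational points. For rational points on Enriques surfaces, the Brauer-Manin obstruction is known not to be the only one \cite{BBMPV}.

\begin{Rem}\label{short}
We do not know whether Theorem \ref{etale} holds when $H^1(Y,\cO_Y)\neq0$. The field $L$ in Theorem \ref{covers} depends on $n$, and the Tate-Shafarevich group of the Picard variety of the twist may have elements of order larger than $n$. Assuming that all such groups are finite gives no bound on these orders. This is why our argument does not settle Colliot-Th\'el\`ene's conjecture even for bielliptic surfaces.
\end{Rem}

\begin{thebibliography}{99}

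\bibitem{AK} A. Altman, S. Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979).

\bibitem{Ba} F. Balestrieri, \emph{Connected descent and Brauer-Manin set for 0-cycles}, arXiv:2611.30562.

\bibitem{BB} F. Balestrieri, J. Berg, \emph{Descent and \'etale-Brauer obstructions for 0-cycles}, Int. Math. Res. Not. (2024).

\bibitem{BBMPV} F. Balestrieri, J. Berg, M. Manes, J. Park, B. Viray, \emph{Insufficiency of the Brauer-Manin obstruction for rational points on Enriques surfaces}, in Directions in Number Theory, Springer, 2016.

\bibitem{BGNSST} F. Balestrieri, A. Greven, R. Newton, S. Sankar, K. Santicola, M. Trip, \emph{Refined obstructions to local-global principles for 0-cycles}, arXiv:2605.08972.

\bibitem{Br} M. Brion, \emph{On extensions of algebraic groups with finite quotient}, Pacific J. Math. 279 (2015).

\bibitem{CGR} V. Chernousov, P. Gille, Z. Reichstein, \emph{Resolving $G$-torsors by abelian base extensions}, J. Algebra 296 (2006).

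\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, Proc. Sympos. Pure Math. 67 (1999).

\bibitem{CTSS} J.-L. Colliot-Th\'el\`ene, F. Scavia, A. Skorobogatov, \emph{Zero-cycles on surfaces dominated by products of hyperelliptic curves}, arXiv:2607.18906.

\bibitem{Ek} T. Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91 (1990).

\bibitem{ES} D. Eriksson, V. Scharaschkin, \emph{On the Brauer-Manin obstruction for zero-cycles on curves}, Acta Arith. 135 (2008); arXiv:math/0602355.

\bibitem{EW} H. Esnault, O. Wittenberg, \emph{On abelian birational sections}, J. Amer. Math. Soc. 23 (2010).

\bibitem{Ha1} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994).

\bibitem{Ha2} D. Harari, \emph{Groupes alg\'ebriques et points rationnels}, Math. Ann. 322 (2002).

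\bibitem{HaSk} D. Harari, A. Skorobogatov, \emph{Non-abelian cohomology and rational points}, Compositio Math. 130 (2002).

\bibitem{HS1} D. Harari, T. Szamuely, \emph{Arithmetic duality theorems for 1-motives}, J. reine angew. Math. 578 (2005).

\bibitem{HS2} D. Harari, T. Szamuely, \emph{Local-global principles for 1-motives}, Duke Math. J. 143 (2008).

\bibitem{HW1} Y. Harpaz, O. Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. 183 (2016).

\bibitem{HW2} Y. Harpaz, O. Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Hu} J. Huebschmann, \emph{Group extensions, crossed pairs and an eight term exact sequence}, J. reine angew. Math. 321 (1981).

\bibitem{Ie} E. Ieronymou, \emph{The Brauer-Manin obstruction for zero-cycles on K3 surfaces}, Int. Math. Res. Not. (2021).

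\bibitem{Li} Y. Liang, \emph{Arithmetic of 0-cycles on varieties defined over number fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem{Linh} Nguyen Manh Linh, \emph{On the descent conjecture for rational points and zero-cycles}, arXiv preprint, 2023.

\bibitem{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

\bibitem{Saito} S. Saito, \emph{Some observations on motivic cohomology of arithmetic schemes}, Invent. Math. 98 (1989).

\bibitem{Sal} P. Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. 91 (1988).

\bibitem{Sk} A. Skorobogatov, \emph{Beyond the Manin obstruction}, Invent. Math. 135 (1999).

\bibitem{SZ} A. Skorobogatov, Yu. Zarhin, \emph{A finiteness theorem for the Brauer group of abelian varieties and K3 surfaces}, J. Algebraic Geom. 17 (2008).

\bibitem{W} O. Wittenberg, \emph{On Albanese torsors and the elementary obstruction}, Math. Ann. 340 (2008).

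\end{thebibliography}
\end{document}
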